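\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\ddbar}{\partial\bar\partial}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Op}{Op}

\begin{document}

\title[The Diederich-Forn{\ae}ss Index and H\"older Estimates]{The Diederich-Forn{\ae}ss Index and H\"older Estimates for the $\dbar$-Neumann Operator in $\C^2$}
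\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\C^2$ be any bounded pseudoconvex domain with smooth boundary, and let $DF(\Omega)$ be its Diederich-Forn{\ae}ss index. We prove that the $\dbar$-Neumann operator preserves the H\"older-Zygmund class $\Lambda^s$, $s>0$, if and only if $DF(\Omega)>\frac{s+1}{s+2}$. The same criterion governs estimates in $\Lambda^s$ for $-1<s\leq0$, so the index can be recovered from the operator. In particular, $DF(\Omega)=1$ if and only if the $\dbar$-Neumann operator preserves every H\"older class.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain whose boundary $M$ is of class $C^\infty$. Its Diederich-Forn{\ae}ss index $DF(\Omega)$ is the supremum of the numbers $0<\eta<1$ for which some defining function $\rho$ makes $-(-\rho)^\eta$ strictly plurisubharmonic on $\Omega$. In this setting it does not matter whether $\rho$ is $C^2$ or $C^\infty$, and the index agrees with the strong index of \cite{Har22}. Let $N$ be the $\dbar$-Neumann operator on $(0,1)$-forms, that is, the inverse in $L^2$ of $\Box=\dbar\dbar^*+\dbar^*\dbar$. We will show that $DF(\Omega)$ determines, and is determined by, the H\"older regularity of $N$.

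Diederich and Forn{\ae}ss proved that the index is positive \cite{DiFo77b}, and that it can be arbitrarily small on their worm domains \cite{DiFo77a}. Berndtsson and Charpentier \cite{BeCh00} showed that the Bergman projection is bounded on the Sobolev space $W^s$ for $0\leq s<\frac12DF(\Omega)$. Higher Sobolev estimates were obtained under extra hypotheses by Kohn \cite{Koh99} and Harrington \cite{Har11}. Liu and Straube \cite{LiSt22} then proved that in $\C^2$ the condition $DF(\Omega)=1$ alone makes $N$ bounded on every $W^s$, $s\geq0$; see \cite{GuSt25} for the complex Green operator. In the other direction, Barrett \cite{Bar92} and Christ \cite{Chr96} proved that regularity fails on the worm domains. These results suggest that the index measures regularity, and the problem of making this relationship precise is emphasized in both \cite{Har22} and \cite{LiSt22}. However, the general theorems above give only sufficient conditions, while the negative ones rely on the geometry of particular domains.

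Much less is known outside of $L^2$. H\"older estimates for $N$ were proved by Greiner and Stein \cite{GrSt77} on strictly pseudoconvex domains. For domains of finite type in $\C^2$, see Fefferman and Kohn \cite{FeKo88} and Chang, Nagel, and Stein \cite{CNS92}. Without finite type, even sup-norm estimates for $\dbar$ can fail, as shown by Sibony \cite{Sib80} in $\C^3$ and by Berndtsson \cite{Ber93} in $\C^2$. We know of no earlier theorem giving H\"older estimates without loss for $N$ on a general class of domains of infinite type.

Write $\Lambda^s$ for the Besov space $B^s_{\infty,\infty}$ and $\|\cdot\|_s$ for its norm. For an integer $k\geq0$ and $0<\lambda<1$, $\Lambda^{k+\lambda}(\Omega)$ is the H\"older space $C^{k,\lambda}(\overline\Omega)$. Our main result is a necessary and sufficient condition, with no hypothesis on the set of weakly pseudoconvex points.

\begin{thm}\label{thm:main}
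Let $\Omega\subset\C^2$ be a bounded pseudoconvex domain with smooth boundary. For $s>-1$, the following are equivalent:
\begin{enumerate}
\item $DF(\Omega)>\dfrac{s+1}{s+2}$,
\item there exists $C>0$ such that $\|Nf\|_s\leq C\|f\|_s$ for all $f\in C^\infty_{(0,1)}(\overline\Omega)$.
\end{enumerate}
When $s>0$, these are also equivalent to:
\begin{enumerate}
\item[(3)] $N$ maps $\Lambda^s_{(0,1)}(\Omega)$ into itself.
\end{enumerate}
\end{thm}

Thus $DF(\Omega)=1-\frac{1}{s_\Omega+2}$, where $s_\Omega\in(-1,\infty]$ is the supremum of the exponents for which (2) holds. When $s_\Omega$ is finite, the estimate fails at $s_\Omega$ itself. Letting $s\to\infty$, we obtain a H\"older counterpart of the theorem of Liu and Straube, together with its converse.

\begin{cor}\label{cor:one}
Let $\Omega$ be as in Theorem \ref{thm:main}. Then $DF(\Omega)=1$ if and only if $N$ preserves $C^{k,\lambda}(\overline\Omega)$ for every integer $k\geq0$ and every $0<\lambda<1$.
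\end{cor}

The index is one whenever $\Omega$ has a defining function that is plurisubharmonic on $M$ \cite{FoHe07}, and whenever $M$ has Property $(P)$ or $(\tilde P)$ (see \cite{Har22}). So $N$ satisfies H\"older estimates of all orders on these domains, which include all smoothly bounded convex domains in $\C^2$. The case $s=0$ of our argument also gives $L^p$ estimates.

\begin{cor}\label{cor:Lp}
Let $\Omega$ be as in Theorem \ref{thm:main}. If $DF(\Omega)>\frac12$, then $N$ is bounded on $L^p_{(0,1)}(\Omega)$ for all $1<p<\infty$.
\end{cor}

The proof passes through a probabilistic formula for the index, which requires some notation. Fix a defining function $r\in C^\infty(\C^2)$ that equals twice the signed distance near $M$ and is constant outside a compact set. With $\partial_j=\partial/\partial z_j$ and $r_j=\partial_jr$, we have $|r_1|^2+|r_2|^2=1$ near $M$. Set
\[
L=r_2\partial_1-r_1\partial_2,\qquad L_r=\bar r_1\partial_1+\bar r_2\partial_2,
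\]
\[
\ell=\ddbar r(L,\bar L),\qquad \alpha=\ddbar r(L,\bar L_r),\qquad q=\re(\bar L\alpha)-|\alpha|^2 .
\]
Here $\ell$ is the Levi-form and $\alpha$ is the value of D'Angelo's one-form on $L$. Let $K=\{x\in M:\ell(x)=0\}$. Let $\zeta_\theta$, $\theta\geq0$, be a complex Brownian motion with $d\zeta\,d\bar\zeta=d\theta$. Regarding $L$ and $L_r$ as $\C^2$-valued functions, we solve the It\^o equations
\begin{equation}\label{eq:sde}
dX=L(X)\,d\zeta-\tfrac12(\ell L_r)(X)\,d\theta,\qquad dY=2\re(\alpha(X)\,d\zeta)+q(X)\,d\theta,
\end{equation}
with $X_0=x\in M$ and $Y_0=0$. The path $X$ stays in $M$ and moves in complex tangential directions. Put
\[
\sigma=\inf\{\theta\geq0:X_\theta\notin K\},\qquad \Gamma_t(x)=\E_x\int_0^\sigma e^{tY_\theta}\,d\theta .
\]

\begin{thm}\label{thm:brownian}
Let $\Omega$ be as in Theorem \ref{thm:main}, let $0<\eta<1$, and let $t=\frac{\eta}{1-\eta}$. Then $\eta<DF(\Omega)$ if and only if $\Gamma_t$ is bounded on $M$.
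\end{thm}

Our starting point is the description of the index by a nonlinear inequality on $K$, due to Liu \cite{Liu19} and Yum \cite{Yum21}, in the form given by Harrington \cite{Har22}. This inequality says that a certain real operator $\cL_t$ has a positive strict supersolution on $K$. We show that, after reduction to the boundary, a wavelet transform of the solution of the $\dbar$-Neumann problem satisfies an equation governed by $\cL_{s+1}$. The maximum principle then gives the estimates. For the converse we show that the norm of the boundary solution operator dominates $\Gamma_{s+1}$. The difficulty is that $K$ may contain Brownian paths without containing any complex curve, so that different paths could cancel. We rule this out with test functions obtained from the Ohsawa-Takegoshi theorem.

Several ingredients come from earlier work. The reduction to the boundary is that of \cite{GrSt77} and \cite{CNS92}. D'Angelo's form entered regularity theory through the commutators of Boas and Straube \cite{BoSt93}, and a family of operators depending on the order of differentiation appears in \cite{Chr96}. Maximum principles for the one-variable problems attached to Hartogs domains are due to Berndtsson \cite{Ber92,Ber96}, and the cancellation just mentioned is the Aharonov-Bohm effect studied on those domains by Christ and Fu \cite{ChFu05}. For Levi-flat boundaries, Adachi \cite{Ada15} related the index to harmonic measures.

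Our method uses the fact that the boundary problem in $\C^2$ is scalar, and it concerns $N$ rather than $\dbar^*N$. We make no claim about whether $L^2$-Sobolev estimates force $DF(\Omega)=1$.

\begin{question}
Is there an operator attached to the $\dbar$-Neumann problem whose regularity determines $DF(\Omega)$ for domains in $\C^n$, $n\geq3$?
\end{question}

Section \ref{sec:examples} contains examples. Section \ref{sec:Lt} introduces $\cL_t$ and relates it to the index. Section \ref{sec:reduction} reduces the $\dbar$-Neumann problem to $M$, and Section \ref{sec:max} proves the maximum principle. The test functions are constructed in Section \ref{sec:paths}. Sections \ref{sec:necessary} and \ref{sec:sufficient} give the lower and upper bounds, which are combined in Section \ref{sec:proofs}. An appendix contains a rescaled Schauder estimate.

\section{Examples}\label{sec:examples}

Nothing in this section is needed for the proofs. Consider first the worm domain $\Omega_\gamma$, $\gamma>\frac\pi2$, normalized as in \cite{Har22}, so that
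\[
K=\left\{z_1=0,\ \left|\log|z_2|^2\right|\leq\gamma-\tfrac\pi2\right\}.
\]
Liu \cite{Liu19} computed $DF(\Omega_\gamma)=\frac{\pi}{2\gamma}$. With $\nu=\frac{\pi}{2\gamma-\pi}$, Theorem \ref{thm:main} says that $N$ satisfies estimates in $\Lambda^s$ exactly when $s<\nu-1$. This matches the singular term $z_1^{\nu-1}$ in the Bergman kernel of the model domain in \cite{Bar92}. The number $\nu$ is also visible in Theorem \ref{thm:brownian}. On $K$, D'Angelo's form is $-2\,d\arg z_2$, so $Y$ is $-2$ times the angle through which the path has wound. Up to time $\sigma$, the process $e^{tY}\cos(t\log|z_2|^2)$ is a local martingale, and the cosine is positive on all of $K$ exactly when $t<\nu$.

Next, let $\Omega$ be convex with an analytic disc in its boundary. Then $N$ is not compact in $L^2$ (see \cite{Str10}), so there is no subelliptic gain from which to start. Nevertheless Corollary \ref{cor:one} applies.

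Finally, consider a Hartogs domain given by $|z_2|<e^{-\phi(z_1)}$, where $\Delta\phi$ vanishes exactly on a compact set with empty interior but nonempty fine interior (see \cite{ChFu05}). Over this set the boundary contains no disc, and yet $\sigma>0$ for suitable starting points. A path may wind around infinitely many holes of the set, and each turn changes $\arg z_2$. This is why we cannot prove necessity by restricting to complex curves in $M$.

\section{The Operators $\cL_t$}\label{sec:Lt}

Let $\nabla$ be the flat connection, and let $\langle\cdot,\cdot\rangle$ be the Hermitian product for which $\partial_1,\partial_2$ are orthonormal. Near $M$, $(L,L_r)$ is a unitary frame, with components $L^j$ and $L_r^j=\bar r_j$. On $M$, $L_r+\bar L_r$ is the outward unit normal. Put $D=L_r-\bar L_r$. Then $T=iD$ is a real unit tangent field orthogonal to the complex tangent space. For any complex vector $Z$,
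\[
\langle\nabla_ZL,L\rangle=\sum_jL_r^j\,Zr_j=-\langle\nabla_ZL_r,L_r\rangle,\qquad
\langle\nabla_ZL,L_r\rangle=-\sum_jL^j\,Zr_j .
\]
Applying $L$ to $|r_1|^2+|r_2|^2=1$ gives $\sum r_{jk}L^jL_r^k=-\alpha$. Hence
\begin{equation}\label{eq:frame}
\nabla_{\bar L}L=\bar\alpha L-\ell L_r,\qquad \langle\nabla_LL,L\rangle=-\alpha,\qquad\langle\nabla_DL,L_r\rangle=2\alpha,
\end{equation}
and therefore
\begin{equation}\label{eq:brackets}
\begin{gathered}
{}[\bar L,L]=\bar\alpha L-\alpha\bar L-\ell D,\\
[L,D]=-\alpha D\quad\text{and}\quad[\bar L,D]=-\bar\alpha D\quad\text{modulo }L,\bar L .
\end{gathered}
\end{equation}
The $D$-component of the Jacobi identity for $\bar L,L,D$ reads $L\bar\alpha-\bar L\alpha=D\ell+O(\ell)$. Since $\ell\geq0$ on $M$, we have $|D\ell|\leq C\sqrt\ell$, so
\begin{equation}\label{eq:closed}
|\im\bar L\alpha|\leq C\sqrt\ell\quad\text{on }M.
\end{equation}

Define real operators on $M$ by
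\[
\cL=\tfrac12\big((\bar L-\bar\alpha)L+(L-\alpha)\bar L\big),\qquad
\cL_t=\cL+t(\bar\alpha L+\alpha\bar L)+tq+t^2|\alpha|^2 .
\]
By \eqref{eq:frame}, $\cL\phi=\ddbar\phi(L,\bar L)-\frac12\ell(L_r+\bar L_r)\phi$ for any extension of $\phi$. By \eqref{eq:brackets},
\begin{equation}\label{eq:factor}
(\bar L+(t-1)\bar\alpha)(L+t\alpha)=\cL_t-\tfrac12\ell D+it\im\bar L\alpha .
\end{equation}
Throughout the paper we write
\[
t_\Omega=\frac{DF(\Omega)}{1-DF(\Omega)}\in(0,\infty].
\]
Condition (1) of Theorem \ref{thm:main} is the inequality $s+1<t_\Omega$.

\begin{lem}\label{lem:super}
Let $t>0$. Then $t<t_\Omega$ if and only if there is a positive $w\in C^\infty(M)$ with $\cL_tw<0$ on $K$.
\end{lem}

\begin{proof}
Let $\alpha_r$ be the real one-form with $\alpha_r(Z)=\ddbar r(Z,\bar L_r)$ for $Z$ of type $(1,0)$, and let $\beta_r=-\frac i2(\partial\alpha_r-\dbar\alpha_r)$. By \cite[Theorem 1.1]{Har22}, $t<t_\Omega$ if and only if some smooth real function $h$ satisfies
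\[
-i\beta_r(L,\bar L)+\ddbar h(L,\bar L)>t|Lh-\alpha|^2\quad\text{on }K.
\]
On $K$ we have $\dbar\alpha_r(\bar L,L)=\bar L\alpha-\alpha_r(\nabla_{\bar L}L)=\bar L\alpha-|\alpha|^2$. So the left-hand side equals $\cL h-q$. It remains to note that
\[
\cL_t(e^{-th})=-te^{-th}\left(\cL h-q-t|Lh-\alpha|^2\right).\qedhere
\]
\end{proof}

The process $X$ in \eqref{eq:sde} has generator $\cL$, and it stays in $M$ because $Lr=\cL r=0$. Let $a>0$ be an additional variable and put $\Theta=a\,\partial/\partial a$. Substituting $t+\Theta$ for $t$ in $\cL_t$ gives a real, degenerate elliptic operator $\cL_{t+\Theta}$ in the variables $(x,a)$. By It\^o's formula, if $v(x,a)$ is smooth and $\sigma'$ is a bounded stopping time up to which $Y$ is bounded, then
\begin{equation}\label{eq:dynkin}
v(x,a)=\E_x\left[e^{tY_{\sigma'}}v(X_{\sigma'},ae^{Y_{\sigma'}})\right]-\E_x\int_0^{\sigma'}e^{tY_\theta}(\cL_{t+\Theta}v)(X_\theta,ae^{Y_\theta})\,d\theta .
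\end{equation}
We will use this with
\[
\sigma_R=\min\big(\sigma,\ R,\ \inf\{\theta:|Y_\theta|\geq R\}\big),
\]
which increases to $\sigma$ as $R\to\infty$.

\begin{prop}\label{prop:brownian}
Let $t>0$. Then $t<t_\Omega$ if and only if $\Gamma_t$ is bounded. In this case there are positive functions $w_A\in C^\infty(M)$, defined for large $A$ and decreasing in $A$, such that
\[
(\cL_t-A\ell)w_A\leq-2\quad\text{on }M,\qquad\lim_{A\to\infty}w_A\leq4\Gamma_t .
\]
\end{prop}

\begin{proof}
If $t<t_\Omega$, Lemma \ref{lem:super} gives $w>0$ with $\cL_tw\leq-1$ on $K$. Then \eqref{eq:dynkin} with $v=w$ and $\sigma'=\sigma_R$ gives $\Gamma_t\leq w$.

Suppose that $\Gamma_t$ is bounded. Put $p_\theta(x)=\E_x[e^{tY_\theta};\sigma\geq\theta]$, so that $\Gamma_t=\int_0^\infty p_\theta\,d\theta$. The Markov property gives $p_{\theta+\theta'}\leq p_\theta\sup_Mp_{\theta'}$, and $p_\theta\leq C$ for $\theta\leq1$. For $\theta\geq1$ we get $p_\theta\leq C\int_{\theta-1}^\theta p_{\theta'}\,d\theta'\leq C\Gamma_t$. So $p_\theta$ is uniformly bounded, and the same inequality now gives $\theta p_\theta\leq C\Gamma_t$. Fix $\theta_1$ with $p_{\theta_1}\leq\frac14$ on $M$, and let
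\[
p^A_\theta(x)=\E_x\exp\Big(tY_\theta-A\int_0^\theta\ell(X_{\theta'})\,d\theta'\Big).
\]
This function is smooth in $(\theta,x)$ and solves $\partial_\theta p^A=(\cL_t-A\ell)p^A$; see \cite{Kun90}. As $A\to\infty$ it decreases to $p_\theta(x)$ for $\theta>0$. The open sets $\{p^A_{\theta_1}<\frac12\}$ increase with $A$ and cover $M$, so they equal $M$ for large $A$. The functions $w_A=4\int_0^{\theta_1}p^A_\theta\,d\theta$ therefore have the stated properties. In particular $t<t_\Omega$, by Lemma \ref{lem:super}.
\end{proof}

\section{Reduction to the Boundary}\label{sec:reduction}

We use the following standard facts \cite{Tay81,Tri83,Joh96}. Let $\Psi^k$ denote the pseudodifferential operators on $M$ of order $k$ and type $(1,0)$. A bounded subset of $\Psi^k$ is uniformly bounded from $\Lambda^s$ to $\Lambda^{s-k}$. Let $J=(1-\Delta_M)^{1/2}$. Fix a real $\varphi_0\in C_0^\infty(\mathbb R)$ equal to one on $[-1,1]$, and put $\varphi(y)=\varphi_0(y)-\varphi_0(2y)$. On $M$ we use the norms
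\begin{equation}\label{eq:norm}
\|V\|_s=\|\varphi_0(J)V\|_{L^\infty}+\sup_{a=2^{-j},\,j\geq1}a^{-s}\|\varphi(aJ)V\|_{L^\infty}.
\end{equation}
Let $\sP$ be harmonic extension from $M$ to $\Omega$, and let $\sG$ be the inverse of $\Box=-\sum\partial_j\dbar_j$ with Dirichlet conditions. Both act on forms coefficientwise. For $s>-1$, $\sG$ is bounded from $\Lambda^s(\Omega)$ to $\Lambda^{s+2}(\Omega)$, and $\|\sP V\|_s$ is comparable to $\|V\|_s$. Also, $\|\sP V\|_{L^2}$ is comparable to $\|V\|_{W^{-1/2}}$. The Dirichlet-to-Neumann map is a classical element of $\Psi^1$ with principal symbol $|\xi|$.

The symbol of $D$ is $\tau=\xi(T)$. The symbols of $L$ and $\bar L$ vanish exactly on the two half-line bundles $\Sigma^\pm=\{\xi:\tau=\pm|\xi|\}$.

For $u=u_1\,d\bar z_1+u_2\,d\bar z_2$, put
\[
\dv u=\partial_1u_1+\partial_2u_2,\qquad\curl u=\dbar_1u_2-\dbar_2u_1 .
\]
These represent $-\dbar^*u$ and $\dbar u$, and
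\begin{equation}\label{eq:box}
-\Box u_1=\dbar_1\dv u-\partial_2\curl u,\qquad-\Box u_2=\dbar_2\dv u+\partial_1\curl u .
\end{equation}
For a function $V$ on $M$, let $VL$ denote the form with coefficients $VL^j$. A smooth form lies in the domain of $\dbar^*$ exactly when its boundary value has this form. Define
\[
\cA V=L_r\sP V|_M,\qquad\cB V=-\curl\sP(VL)|_M,\qquad\cB_\kappa=\cB+\kappa J^{-1}\quad(\kappa\geq0).
\]

\begin{lem}\label{lem:AB}
The operators $\cA$ and $\cB$ are classical elements of $\Psi^1$, with principal symbols $\frac12(|\xi|+\tau)$ and $\frac12(|\xi|-\tau)$. There is a classical $B\in\Psi^0$, whose principal symbol vanishes on $\Sigma^+$, such that
\begin{equation}\label{eq:AB}
\cA\cB=-\bar L(L+\alpha+B).
\end{equation}
\end{lem}

\begin{proof}
The symbols follow from $\partial_j=\bar L^jL+r_jL_r$, its conjugate, and the fact that $2L_r=(L_r+\bar L_r)+D$. Let $u=\sP(VL)$. Multiply the two identities in \eqref{eq:box} by $\bar L^1$ and $\bar L^2$ and add. This gives $L_r\curl u=\bar L\dv u$. Since $\curl u$ is harmonic, we obtain $\cA\cB V=-\bar L(\dv u|_M)$. Because $\sum r_jL^j=0$, on $M$ we have
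\[
\dv u=\sum_j\bar L^jL(VL^j)+\sum_jr_j\cA(VL^j)=LV-\alpha V+\sum_jr_j[\cA,L^j]V .
\]
The symbol of $\cA$ differs from $\tau$ by a function vanishing to second order on $\Sigma^+$. So on $\Sigma^+$ the principal symbol of $[\cA,L^j]$ is $DL^j$. By \eqref{eq:frame}, $\sum r_jDL^j=2\alpha$.
\end{proof}

\begin{lem}\label{lem:L2}
For $\kappa\geq0$ and $g\in W^{1/2}(M)$, the equation $\cB_\kappa V=g$ has exactly one solution $V=\cB_\kappa^{-1}g$ in $W^{-1/2}(M)$. It satisfies $\|V\|_{W^{-1/2}}\leq C\|g\|_{W^{1/2}}$ with $C$ independent of $\kappa$. For $f\in L^2_{(0,1)}(\Omega)$,
\begin{equation}\label{eq:N}
Nf=\sG f+\sP(VL),\qquad\text{where }V=\cB^{-1}(\curl\sG f|_M).
\end{equation}
\end{lem}

\begin{proof}
Let $Q(u,u')=(\dv u,\dv u')+(\curl u,\curl u')$ be the Dirichlet form of $\Box$. If $u\in W^2$ and $u'$ is smooth with boundary value $V'L$, then \eqref{eq:box} and integration by parts give
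\begin{equation}\label{eq:green}
Q(u,u')=(\Box u,u')-\tfrac12\int_M\curl u\;\overline{V'}\,dS .
\end{equation}
Thus $(\cB V,V')=2Q(\sP(VL),\sP(V'L))$ for smooth $V$ and $V'$. So $\cB$ is symmetric, and H\"ormander's estimate $\|u\|^2_{L^2}\leq CQ(u,u)$ gives $(\cB_\kappa V,V)\geq c\|V\|_{W^{-1/2}}^2$. The Friedrichs construction now yields a solution with the stated bound. It lies in the completion of $C^\infty(M)$ for the form $(\cB_\kappa V,V)$.

For uniqueness, let $P=J^{1/2}\cB_\kappa J^{1/2}\in\Psi^2$, and suppose that $U\in L^2$ and $PU=0$. With $S=\varphi_0(aJ)$,
\[
c\|SU\|^2_{L^2}\leq(PSU,SU)=-\tfrac12([S,[S,P]]U,U).
\]
The double commutator is bounded in $\Psi^0$, and it tends to zero on smooth functions as $a\to0$. Hence it tends to zero strongly on $L^2$, and $U=0$.

Finally, let $V$ be as in \eqref{eq:N}. Since $V$ lies in the completion above, $\sP(VL)$ lies in the domain of $Q$. By \eqref{eq:green}, $u=\sG f+\sP(VL)$ satisfies $Q(u,u')=(f,u')$ for all smooth $u'$ in that domain. Such forms are dense \cite[Proposition 2.3]{Str10}, so $u=Nf$.
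\end{proof}

\section{A Maximum Principle}\label{sec:max}

In this section $s$ is any real number, $t=s+1$, and $0\leq\kappa\leq\kappa_0$. We assume that
\[
V\in\Lambda^s(M),\qquad g=\cB_\kappa V\in\Lambda^{s+1}(M),
\]
and we put $\cM=\|V\|_s+\|g\|_{s+1}$. Constants do not depend on $V$, $\kappa$, or $a$. We write $\nabla_b^k$ for any product of $k$ factors, each equal to $L$ or $\bar L$.

We say that a family $R=(R_a)_{0<a\leq1}$ belongs to $\cR^k$ if $\{a^{-\mu}\Theta^jR_a\}$ is bounded in $\Psi^{k+\mu}$ for every $\mu\leq2$ and $j\geq0$. The usual symbol calculus holds for these families, with principal symbols defined modulo $\cR^{k-1}$. For example, $a^{-k}\varphi(aJ)$ belongs to $\cR^k$ for every $k$ and has principal symbol $a^{-k}\varphi(a|\xi|)$. If $R\in\cR^k$, $m-k<2$, and $\gamma>0$, then
\begin{equation}\label{eq:R}
\|R_aU\|_\gamma\leq Ca^{m-k-\gamma}\|U\|_m,\qquad\|R_aU\|_{L^\infty}\leq Ca^{m-k}\|U\|_m .
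\end{equation}
The first estimate is the case $\mu=m-k-\gamma$ of the definition. It also holds for small negative $\gamma$, and the second then follows from $\|\phi\|_{L^\infty}^2\leq C\|\phi\|_\gamma\|\phi\|_{-\gamma}$.

Fix a linear quantization $\Op$ on $M$ and a real cutoff $\chi$ on $T^*M$ with the following properties. It vanishes where $|\xi|\leq1$ or $\tau\leq\frac12|\xi|$. For $|\xi|\geq2$ it is homogeneous of degree zero and equals one near $\Sigma^+$. Define
\[
\psi(y)=y^2e^{-y},\qquad W_a=\Op\big(\chi\,\tau^s\psi(a\tau)\big),
\]
so that $W\in\cR^s$, and set
\[
v(x,a)=(W_aV)(x),\qquad F(x,a)=(W_a\cA g)(x).
\]
These functions are smooth on $M\times(0,1]$. By \eqref{eq:R},
\begin{equation}\label{eq:vF}
|v|+|\Theta v|\leq C\|V\|_s,\qquad|F|\leq C\|g\|_{s+1},
\end{equation}
with $C$ locally uniform in $s$. Conversely, $v$ controls $V$.

\begin{lem}\label{lem:reconstruct}
For $0<a\leq1$ we have $a^{-s}\|\varphi(aJ)V\|_{L^\infty}\leq C\|v(\cdot,a)\|_{L^\infty}+Ca\cM$.
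\end{lem}

\begin{proof}
We may assume that $a$ is small. Let $\chi_1$ be a conic cutoff that equals one near $\Sigma^+$ and is supported, for $|\xi|\geq2$, where $\chi=1$. Let $R\in\cR^0$ and $R'\in\cR^{s-1}$ have symbols
\[
\frac{\chi_1\varphi(a|\xi|)}{(a\tau)^s\psi(a\tau)}\qquad\text{and}\qquad\frac{2(1-\chi_1)a^{-s}\varphi(a|\xi|)}{|\xi|-\tau}.
\]
Then $a^{-s}\varphi(aJ)-R_aW_a-R'_a\cB_\kappa\in\cR^{s-1}$. Apply \eqref{eq:R}, using $L^\infty\subset\Lambda^0$.
\end{proof}

The next lemma controls the error terms in our computation.

\begin{lem}\label{lem:horizontal}
If $R\in\cR^{s-1}$ and $0\leq k\leq2$, then $|\nabla_b^kR_aV|\leq Ca^{1/4}(1+\ell/a)\cM$ on $M$.
\end{lem}

\begin{proof}
Normalize so that $\cM=1$. Let $\gamma=\frac1{12}$ and $\phi=R_aV$. By \eqref{eq:R},
\[
\|\phi\|_{L^\infty}+a^2\|T^2\phi\|_\gamma\leq Ca^{1-\gamma}.
\]
By \eqref{eq:AB},
\begin{equation}\label{eq:LLV}
\bar LLV=-\cA g-\bar L(\alpha+B)V+\kappa\cA J^{-1}V,
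\end{equation}
so $\|\bar LLV\|_{s-1}\leq C$. Since $[\bar LL,R]\in\cR^s$, we get $\|\bar LL\phi\|_\gamma\leq Ca^{-\gamma}$. Lemma \ref{lem:schauder} with $\varrho=a^{1/2}$ now gives $|\nabla_b\phi|\leq Ca^{1/2-\gamma}$. Take $R_a=a^{1-s}\varphi(aJ)$ and commute it with $\nabla_b$. By \eqref{eq:norm} we conclude that
\[
\|\nabla_bV\|_{s-1/2-\gamma}\leq C.
\]

Return to a general $R$. Commuting $\bar L$ with $\alpha+B$ in \eqref{eq:LLV}, we now have $\|\bar LLV\|_{s-1/2-\gamma}\leq C$. Moreover,
\[
[\bar LL,R]=[\bar L,R]L+[L,R]\bar L+[\bar L,[L,R]],
\]
and all three commutators on the right lie in $\cR^{s-1}$. Hence $\|\bar LL\phi\|_\gamma\leq Ca^{1/2-2\gamma}$. Apply Lemma \ref{lem:schauder} at $p\in M$ with $\varrho^2=a/(\ell(p)+a^{1/3})$. We obtain
\[
|\nabla_b^k\phi(p)|\leq C\big(a^{1-\gamma}\varrho^{-2}+a^{1/2-2\gamma}\big)\leq C\big(a^{-1/12}\ell(p)+a^{1/4}\big).\qedhere
\]
\end{proof}

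\begin{prop}\label{prop:equation}
Let $\cD=\cL_{t+\Theta}-\kappa-\frac{\ell}{2a}(2-\Theta)$. Then on $M\times(0,1]$,
\[
|\cD v+F|\leq Ca^{1/4}(1+\ell/a)\cM .
\]
\end{prop}

\begin{proof}
Suppose that a family in $\cR^s$ has a principal symbol that is supported where $\tau\geq\frac12|\xi|$ and vanishes on $\Sigma^+$ for large $|\xi|$. By Taylor's formula in the fibers, it can be written as
\[
LR'+\bar LR''+R''',\qquad R',R'',R'''\in\cR^{s-1}.
\]
We write $\equiv$ for equality modulo families of this form.

Near $\Sigma^+$, the symbol of $W$ is the function $\Psi(\tau)=\tau^s\psi(a\tau)$, which satisfies $\tau\Psi'=(s+\Theta)\Psi$. There the principal symbol of $[L,W]$ is $\Psi'(\tau)$ times the symbol of $[L,D]$. By \eqref{eq:brackets}, it equals $-\alpha(s+\Theta)\Psi$ on $\Sigma^+$. The same argument applies to $\bar L$. With Lemma \ref{lem:AB}, this gives
\begin{align*}
W\bar L&\equiv(\bar L+(s+\Theta)\bar\alpha)W,\\
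W(L+\alpha+B)&\equiv(L+(s+1+\Theta)\alpha)W,\\
W\cA J^{-1}&\equiv W .
\end{align*}
Multiply the first relation on the right by $L+\alpha+B$, substitute the second, and use \eqref{eq:AB}. We find that
\[
W\cA\cB_\kappa+(\bar L+(t+\Theta-1)\bar\alpha)(L+(t+\Theta)\alpha)W-\kappa W
\]
is a finite sum of terms $\nabla_b^kR$ with $k\leq2$ and $R\in\cR^{s-1}$. Apply this operator to $V$. By Lemma \ref{lem:horizontal} and \eqref{eq:factor},
\[
\left|F+\cL_{t+\Theta}v-\kappa v-\tfrac12\ell Dv+i(\im\bar L\alpha)(t+\Theta)v\right|\leq Ca^{1/4}(1+\ell/a)\cM .
\]
By \eqref{eq:closed} and \eqref{eq:vF}, the last term on the left is at most $C\sqrt\ell\,\cM$. Since $\sqrt\ell\leq a^{1/4}+a^{-1/4}\ell$, it can be absorbed on the right. Finally, $y\psi=2\psi-y\psi'$, so $DW-a^{-1}(2-\Theta)W\in\cR^s$. Replacing $\ell Dv$ by $\frac\ell a(2-\Theta)v$ therefore costs at most $C\ell\cM$, which can also be absorbed.
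\end{proof}

Thus the Levi-form, which enters \eqref{eq:factor} through the non-real term $\ell D$, has become a real damping term.

\begin{prop}\label{prop:comparison}
Let $0<\epsilon\leq\frac18$ and $A\geq0$. Suppose that $w\in C^\infty(M)$ is positive and
\begin{equation}\label{eq:barrier}
(\cL_{t+\mu}-\kappa-A\ell)w\leq-1\quad\text{on }M\text{ for all }|\mu|\leq\epsilon .
\end{equation}
Then the following hold.
\begin{enumerate}
\item On $M\times(0,1]$ we have $|v(x,a)|\leq w(x)\left(\sup|F|+Ca^\epsilon\cM\right)$, where $C$ may depend on $w$ and $A$.
\item If $g\in\Lambda^{s+1+\epsilon}$, then $V\in\Lambda^{s+\epsilon}$.
\end{enumerate}
\end{prop}

\begin{proof}
There are $a_0,c_0\in(0,1)$ such that, for $a\leq a_0$ and $|\mu|\leq\epsilon$,
\[
\cD(a^\mu w)=a^\mu\Big((\cL_{t+\mu}-\kappa)w-\frac{2-\mu}{2a}\,\ell w\Big)\leq-a^\mu(1+c_0\ell/a).
\]
For $\eta>0$, put
\[
\Phi=w\left(\sup|F|+C_1a^\epsilon\cM+\eta a^{-\epsilon}\right).
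\]
By Proposition \ref{prop:equation} and \eqref{eq:vF}, we can choose $C_1$, independently of $\eta$, so that $\cD\Phi<-|\cD v|$ for $a\leq a_0$ and $\Phi\geq|v|$ for $a\geq a_0$.

Let $v'=\re(\lambda v)$ for a constant $\lambda$ with $|\lambda|=1$, and suppose that $m=\sup v'/\Phi>1$. Since $v$ is bounded, $v'/\Phi\to0$ uniformly as $a\to0$. So the supremum is attained at a point with $0<a<a_0$. At that point $v'-m\Phi$ attains its maximum value zero. As $\cD$ is real and degenerate elliptic, $\cD(v'-m\Phi)\leq0$ there. This contradicts $\cD\Phi<-|\cD v|$. Hence $|v|\leq\Phi$, and letting $\eta\to0$ proves (1).

If $g\in\Lambda^{s+1+\epsilon}$, then $F=O(a^\epsilon)$ by \eqref{eq:R}. The same argument with $\Phi=w(C_2a^\epsilon+\eta a^{-\epsilon})$ gives $v=O(a^\epsilon)$. Lemma \ref{lem:reconstruct} now gives (2).
\end{proof}

\section{Paths in the Weakly Pseudoconvex Set}\label{sec:paths}

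We next construct functions that are uniformly bounded in $\Lambda^0$, but are logarithmically large along most paths that stay in $K$.

\begin{lem}\label{lem:test}
Let $x\in K$ satisfy $\Prob_x(\sigma>0)>0$. For small $\delta>0$ there are nonnegative functions $b_\delta\in C^\infty(M)$ such that
\[
\|b_\delta\|_0\leq C,\qquad\|b_\delta\|_1\leq C/\delta,
\]
with $C$ depending only on $\Omega$, and such that for every $\theta_0>0$,
\[
\lim_{\delta\to0}\Prob_x\left(\sigma\geq\theta_0\text{ and }b_\delta(X_{\theta_0})<\tfrac13\log\tfrac1\delta\right)=0 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: the path consists of points of infinite type.} Suppose that a smooth function $\phi$ almost surely vanishes along the path up to time $\sigma$. Its quadratic variation $\int_0^\sigma(|L\phi|^2+|\bar L\phi|^2)(X_\theta)\,d\theta$ is then zero. By continuity, $L\phi$ and $\bar L\phi$ vanish along the path up to time $\sigma$ on the event $\{\sigma>0\}$. In particular they vanish at $x$, which covers the event $\{\sigma=0\}$. Starting with $\phi=\ell$, we find that almost surely all the derivatives $\nabla_b^k\ell$ vanish at every point $y=X_\theta$ with $\theta\leq\sigma$. By \cite{Koh72,BlGr77}, for each such $y$ and each $k$ there is a holomorphic curve $\gamma$ with
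\begin{equation}\label{eq:curve}
\gamma(0)=y,\qquad\gamma'(0)=L(y),\qquad r(\gamma(\lambda))=O(|\lambda|^k).
\end{equation}

\emph{Step 2: a parallel path inside $\Omega$.} Fix $\theta_0$. In Steps 2 and 3, constants may depend on $\theta_0$. Let $Z$ solve
\[
dZ=L(Z)\,d\zeta,\qquad Z_0=x-\delta L_r(x).
\]
Up to time $\sigma$, $X$ solves the same equation. Since $L$ is Lipschitz,
\[
\E\sup_{\theta\leq\min(\theta_0,\sigma)}|Z_\theta-X_\theta|^2\leq C\delta^2 .
\]
Let $\varsigma$ be the minimum of $\theta_0$, $\sigma$, and the first time at which $|Z-X|=\delta\log\frac1\delta$. The event $E_\delta=\{\varsigma=\min(\theta_0,\sigma)\}$ has probability tending to one.

Since $Lr=0$, It\^o's formula gives $d(r(Z))=\ell(Z)\,d\theta$. The function $\ell|_M$ is nonnegative and vanishes at $X_\theta$ for $\theta\leq\varsigma$. So for these times
\[
|\ell(Z)|\leq C|r(Z)|+C|Z-X|^2\leq C|r(Z)|+C\delta^2\log^2\delta .
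\]
By Gronwall's inequality, $c\delta\leq-r(Z_\theta)\leq C\delta$ for $\theta\leq\varsigma$ when $\delta$ is small.

\emph{Step 3: a holomorphic function that stays large.} By the theorem of Ohsawa and Takegoshi \cite{OhTa87}, the Bergman kernel of $\Omega$ on the diagonal is at least a constant times the inverse square of the distance to $M$. So there is a holomorphic function $H=H_\delta$, independent of $\theta_0$, with
\[
\|H\|_{L^2(\Omega)}=1,\qquad|H(Z_0)|\geq c/\delta .
\]
Put
\[
\omega_\delta=\frac{\log(1+|H(Z_\varsigma)|^2)}{2\log\frac1\delta}.
\]
The generator of $Z$ is $\phi\mapsto\ddbar\phi(L,\bar L)$, and $\log(1+|H|^2)$ is plurisubharmonic. Therefore $\liminf_{\delta\to0}\E\,\omega_\delta\geq1$. The mean value inequality gives $|H(Z_\varsigma)|\leq C\delta^{-2}$, so $0\leq\omega_\delta\leq3$ for small $\delta$.

Step 1 gives a better upper bound. Fix a path, let $y=X_{\min(\theta_0,\sigma)}$, and let $\epsilon>0$. Choose $\gamma$ as in \eqref{eq:curve} with $k\epsilon>1$. Suppose that $|z-y|\leq\delta\log\frac1\delta$ and $r(z)\leq-c\delta$. Consider the map
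\[
(\lambda,\mu)\mapsto z+\gamma(\lambda)-y+\mu L_r(y),\qquad|\lambda|\leq\delta^\epsilon,\quad|\mu|\leq c'\delta .
\]
On its image, $r$ equals $r(z)+r(\gamma(\lambda))+O(|z-y||\lambda|)+O(|\mu|)$. This is negative if $c'$ and $\delta$ are small. The map is injective and its Jacobian is close to one. The mean value inequality on the bidisc therefore gives $|H(z)|\leq C\delta^{-1-\epsilon}$, where $C$ depends on $y$ and $\epsilon$ but not on $\delta$.

On $E_\delta$ this applies to $z=Z_\varsigma$. Hence $(\omega_\delta-1)^+\to0$ in probability, and so in mean. Since $\liminf\E\,\omega_\delta\geq1$, we also have $\E(\omega_\delta-1)^-\to0$. Thus $\omega_\delta\to1$ in probability.

\emph{Step 4: the test function.} For $y\in M$, define
\[
p_\delta(y)=1+\int_\Omega\frac{|H(z)|^2\,dV(z)}{(\delta^2+|y-z|^2)^{5/4}},\qquad b_\delta=\log p_\delta .
\]
On the event $E_\delta\cap\{\sigma\geq\theta_0\}$, integrate only over a ball of radius $c'\delta$ about $Z_{\theta_0}$, and use the mean value inequality. This gives
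\[
p_\delta(X_{\theta_0})\geq c\left(\delta\log\tfrac1\delta\right)^{-5/2}\delta^4\,|H(Z_{\theta_0})|^2 .
\]
By Step 3, the right-hand side exceeds $\delta^{-1/3}$ outside an event whose probability tends to zero.

Since $\frac52<3=\dim M$, the mean of $(\delta^2+|y-z|^2)^{-5/4}$ over any ball in $M$ is at most $C$ times its infimum on that ball, uniformly in $z$ and $\delta$. The function $p_\delta$ inherits this property, and $\int_Mp_\delta\,dS\leq C$. By Jensen's inequality, the mean of $b_\delta-\inf b_\delta$ over each ball is at most $\log C$. This is the argument of Coifman and Rochberg \cite{CoRo80}. So $b_\delta$ is bounded in $L^1\cap BMO$, and hence in $\Lambda^0$. Finally, $|dp_\delta|\leq Cp_\delta/\delta$, which gives $\|b_\delta\|_1\leq C/\delta$.
\end{proof}

\section{H\"older Estimates: Necessary Conditions}\label{sec:necessary}

\begin{prop}\label{prop:necessary}
Let $0<t=s+1<t_\Omega$. Suppose that $\|\cB^{-1}g\|_s\leq C_0\|g\|_{s+1}$ for all $g\in C^\infty(M)$. Then $\sup_M\Gamma_t\leq CC_0$, where $C$ stays bounded as $s$ ranges over a bounded set.
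\end{prop}

\begin{proof}
In this proof, $C$ depends only on $\Omega$ and on a bound for $|s|$. The constants implicit in $O(\cdot)$ may depend on anything except $\delta$, $a$, and the path. Fix $x\in K$ with $\Prob_x(\sigma>0)>0$; at all other points $\Gamma_t$ vanishes. Let $b=b_\delta$ be given by Lemma \ref{lem:test}, and put
\[
S=\Op\left(\frac{2\chi\tau^{-s}}{|\xi|+\tau}\right)\in\Psi^{-s-1},\qquad g=Sb,\qquad V=\cB^{-1}g .
\]
Define $v$ and $F$ as in Section \ref{sec:max}, with $\kappa=0$. Then $\cM=O(1)$, and by \eqref{eq:vF} and \eqref{eq:R},
\begin{equation}\label{eq:bounds}
|v|\leq CC_0,\qquad|F|\leq C\min(1,a/\delta).
\end{equation}
Fix $R>0$. Up to time $\sigma_R$ we have $\ell(X)=0$. So Proposition \ref{prop:equation} and \eqref{eq:dynkin} give, for $a\leq e^{-R}$,
\begin{multline}\label{eq:representation}
\E_x\int_0^{\sigma_R}e^{tY_\theta}F(X_\theta,ae^{Y_\theta})\,d\theta\\
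=v(x,a)-\E_x\left[e^{tY_{\sigma_R}}v(X_{\sigma_R},ae^{Y_{\sigma_R}})\right]+O(a^{1/4}).
\end{multline}
We integrate the real part over $\delta\leq a\leq e^{-R}$ against $da/a$, divide by $\log\frac1\delta$, and let $\delta\to0$.

\emph{The right-hand side.} The first term contributes at most $CC_0$, and the error term contributes zero. Let $w_A$ be given by Proposition \ref{prop:brownian}. It satisfies \eqref{eq:barrier} for some $\epsilon>0$. By Proposition \ref{prop:comparison}(1), $|v|\leq w_A(C+O(a^\epsilon))$. So the second term contributes at most $C\,\E_x[e^{tY_{\sigma_R}}w_A(X_{\sigma_R})]$ for every large $A$. Letting $A\to\infty$ and using the strong Markov property, we bound this contribution by
\[
C\,\E_x\left[e^{tY_{\sigma_R}}\Gamma_t(X_{\sigma_R})\right]=C\,\E_x\int_{\sigma_R}^\sigma e^{tY_\theta}\,d\theta .
\]

\emph{The left-hand side.} Let $\Pi=\int_0^1W_a\cA S\,\frac{da}a$. Since $\int_0^1\psi(a\tau)\frac{da}a=1-(1+\tau)e^{-\tau}$, $\Pi$ is an element of $\Psi^0$ with principal symbol $\chi^2$. By \eqref{eq:bounds}, for $y\in M$ and $|Y|\leq R$,
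\[
\int_\delta^{e^{-R}}F(y,ae^Y)\,\frac{da}a=(\Pi b)(y)+O(1).
\]
As $b$ is real, $2\re\Pi b=(\Pi+\overline\Pi)b$, where $\overline\Pi\phi=\overline{\Pi\bar\phi}$ has principal symbol $\chi^2(y,-\xi)$. The principal symbol of $I-\Pi-\overline\Pi$ vanishes near $\Sigma^+\cup\Sigma^-$, and $\cL_t$ is elliptic away from this set. Therefore
\[
2\re\Pi b=b+\cL_tS_2b+S_1b,\qquad S_2\in\Psi^{-2},\quad S_1\in\Psi^{-1}.
\]
Both $S_1b$ and $S_2b$ are $O(1)$, because $\|b\|_0\leq C$. By \eqref{eq:dynkin} applied to $S_2b$,
\[
\E_x\int_0^{\sigma_R}e^{tY_\theta}(\cL_tS_2b)(X_\theta)\,d\theta=O(1).
\]
So the integrated real part of the left-hand side of \eqref{eq:representation} is
\[
\tfrac12\,\E_x\int_0^{\sigma_R}e^{tY_\theta}b_\delta(X_\theta)\,d\theta+O(1).
\]
Recall that $b_\delta\geq0$. By Lemma \ref{lem:test} and dominated convergence, this is at least $\left(\frac16\E_x\int_0^{\sigma_R}e^{tY_\theta}d\theta-o(1)\right)\log\frac1\delta$.

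We have proved that
\[
\tfrac16\,\E_x\int_0^{\sigma_R}e^{tY_\theta}\,d\theta\leq CC_0+C\,\E_x\int_{\sigma_R}^\sigma e^{tY_\theta}\,d\theta .
\]
Since $t<t_\Omega$, $\Gamma_t(x)$ is finite. Hence the last term tends to zero as $R\to\infty$.
\end{proof}

\section{H\"older Estimates: Sufficient Conditions}\label{sec:sufficient}

Proposition \ref{prop:comparison} applies only to solutions that already lie in $\Lambda^s$. Christ's work on the worm domain \cite{Chr96} shows that such a priori information need not imply regularity. We close the gap by starting from a large value of $\kappa$, a device that goes back to Kohn and Nirenberg \cite{KoNi65}.

\begin{prop}\label{prop:sufficient}
Let $0<t=s+1<t_\Omega$. There is a constant $C$ such that $\|\cB^{-1}g\|_s\leq C\|g\|_{s+1}$ for all $g\in\Lambda^{s+1}(M)\cap W^{1/2}(M)$.
\end{prop}

\begin{proof}
Choose $\kappa_0$ so large that $(\cL_{t'}-\kappa_0)1\leq-1$ for $-2\leq t'\leq t+2$. Let $\mathcal Z$ be the Banach space $\{V\in\Lambda^s:\cB V\in\Lambda^{s+1}\}$ with the graph norm.

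\emph{Step 1: an a priori estimate.} By Proposition \ref{prop:brownian}, one choice of $w$, $A$, and $\epsilon$ satisfies \eqref{eq:barrier} for all $\kappa\geq0$. Let $V\in\mathcal Z$, $0\leq\kappa\leq\kappa_0$, and $g=\cB_\kappa V$. Proposition \ref{prop:comparison}(1) and Lemma \ref{lem:reconstruct} give
\[
a^{-s}\|\varphi(aJ)V\|_{L^\infty}\leq C\|g\|_{s+1}+Ca^\epsilon\|V\|_s .
\]
For $a$ below a fixed threshold, the last term is at most $\frac12\|V\|_s$. The finitely many remaining terms in \eqref{eq:norm} are bounded by $C\|V\|_{-2}$. Hence
\begin{equation}\label{eq:apriori}
\|V\|_s\leq C\left(\|\cB_\kappa V\|_{s+1}+\|V\|_{-2}\right),\qquad V\in\mathcal Z,\quad0\leq\kappa\leq\kappa_0 .
\end{equation}

\emph{Step 2: regularity for $\kappa=\kappa_0$.} Here $w=1$ and $A=0$ satisfy \eqref{eq:barrier} at every exponent between $-2$ and $s+1$, for any $\epsilon\leq\frac18$. Finitely many applications of Proposition \ref{prop:comparison}(2) give
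\begin{equation}\label{eq:bootstrap}
V\in\Lambda^{-2},\ \ \cB_{\kappa_0}V\in\Lambda^{m+1},\ \ -2\leq m\leq s+1\quad\Longrightarrow\quad V\in\Lambda^m .
\end{equation}

\emph{Step 3: regularity for all $\kappa$.} Let $\mathcal X=\Lambda^s\cap W^{-1/2}$ and $\mathcal Y=\Lambda^{s+1}\cap W^{1/2}$. Call $\kappa\in[0,\kappa_0]$ good if $\cB_\kappa^{-1}\mathcal Y\subset\mathcal X$. Since $\dim M=3$, we have $W^{-1/2}\subset\Lambda^{-2}$. So $\kappa_0$ is good, by \eqref{eq:bootstrap}. By \eqref{eq:apriori} and Lemma \ref{lem:L2}, the norm of $\cB_\kappa^{-1}:\mathcal Y\to\mathcal X$ is bounded uniformly over all good $\kappa$. The operator $J^{-1}$ is bounded from $\mathcal X$ to $\mathcal Y$. A Neumann series and the uniqueness in Lemma \ref{lem:L2} now show that every $\kappa'\in[0,\kappa_0]$ within a fixed distance of a good $\kappa$ is good. Thus every $\kappa\in[0,\kappa_0]$ is good.

\emph{Step 4: removing the weak norm.} The operators $\cB_\kappa:\mathcal Z\to\Lambda^{s+1}$ depend continuously on $\kappa$ in operator norm. The inclusion $\mathcal Z\subset\Lambda^{-2}$ is compact. So by \eqref{eq:apriori}, each $\cB_\kappa$ has finite-dimensional kernel and closed range.

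By Step 3 the range contains $C^\infty(M)$. Any $g\in\Lambda^{s+1}$ is the distributional limit of smooth functions $g_j$ that are bounded in $\Lambda^{s+1}$. Since the range is closed, we can solve $\cB_\kappa V_j=g_j$ with $V_j$ bounded in $\Lambda^s$. A subsequence converges in $\Lambda^{-2}$ to a solution $V\in\mathcal Z$ of $\cB_\kappa V=g$. Thus each $\cB_\kappa$ is a surjective Fredholm operator, and its index does not depend on $\kappa$.

By \eqref{eq:bootstrap}, the kernel of $\cB_{\kappa_0}$ lies in $\Lambda^{s+1}\subset W^{-1/2}$, so it is trivial by Lemma \ref{lem:L2}. The index is therefore zero, and $\cB:\mathcal Z\to\Lambda^{s+1}$ is an isomorphism. By Step 3, its inverse agrees with $\cB^{-1}$ on $\mathcal Y$.
\end{proof}

\section{Proofs of the Main Theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:brownian}]
Since $\eta<DF(\Omega)$ if and only if $t<t_\Omega$, this is the first assertion of Proposition \ref{prop:brownian}.
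\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Assume (1), so that $0<s+1<t_\Omega$. If $f\in\Lambda^s\cap L^2$, then $g=\curl\sG f|_M$ lies in $\Lambda^{s+1}\cap W^{1/2}$, and $\|g\|_{s+1}\leq C\|f\|_s$. By Proposition \ref{prop:sufficient} and \eqref{eq:N}, $\|Nf\|_s\leq C\|f\|_s$. This proves (2), and also (3) when $s>0$. When $s>0$, (3) implies (2) by the closed graph theorem.

Assume (2). Given $g\in C^\infty(M)$, let $u=-r\sP(gL)$ and $f=\Box u$. Then $f$ is smooth on $\overline\Omega$, $\sG f=u$, and $\curl u|_M=g$. Since $\sP(gL)$ is harmonic, $f$ involves at most one derivative of it. So $\|u\|_s+\|f\|_s\leq C\|g\|_{s+1}$. By \eqref{eq:N}, $V=\cB^{-1}g$ satisfies $\sP(VL)=Nf-u$. Hence
\begin{equation}\label{eq:boundary}
\|\cB^{-1}g\|_s\leq C\|g\|_{s+1}\quad\text{for all }g\in C^\infty(M).
\end{equation}

Suppose that (1) fails, so that $t_\Omega\leq s+1$. Since $t_\Omega>0$ by \cite{DiFo77b}, we may choose $s_1$ with $0<s_1+1<t_\Omega$. By Proposition \ref{prop:sufficient}, \eqref{eq:boundary} also holds with $s_1$ in place of $s$.

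We claim that it holds for all $s'\in[s_1,s]$ with a single constant. Given $a=2^{-j}$, split $g=g'+g''$ with $g'=\varphi_0(aJ)g$. By \eqref{eq:norm},
\[
\|g'\|_{s+1}\leq Ca^{s'-s}\|g\|_{s'+1},\qquad\|g''\|_{s_1+1}\leq Ca^{s'-s_1}\|g\|_{s'+1},
\]
uniformly in $s'$. Applying the two endpoint estimates to $g'$ and $g''$ gives
\[
\|\varphi(aJ)\cB^{-1}g\|_{L^\infty}\leq Ca^{s'}\|g\|_{s'+1}.
\]
The first term in \eqref{eq:norm} is controlled by the estimate at $s_1$. This proves the claim.

Proposition \ref{prop:necessary} now bounds $\Gamma_t$ uniformly for $s_1+1\leq t<t_\Omega$. By Fatou's lemma, $\Gamma_{t_\Omega}$ is bounded. Proposition \ref{prop:brownian} then gives $t_\Omega<t_\Omega$, a contradiction. So (2) implies (1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:one}]
Apply Theorem \ref{thm:main} with $s=k+\lambda$, and note that $\frac{s+1}{s+2}$ increases to one as $s\to\infty$.
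\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Lp}]
Here $t_\Omega>1$, so $\cB^{-1}$ is bounded from $\Lambda^1$ to $\Lambda^0$ by Proposition \ref{prop:sufficient}. By Lemma \ref{lem:L2}, it is bounded from $W^{1/2}$ to $W^{-1/2}$. By interpolation, it is bounded from $B^{1-1/p}_{p,p}(M)$ to $B^{-1/p}_{p,p}(M)$ for $2\leq p<\infty$. The map $f\mapsto\curl\sG f|_M$ takes $L^p(\Omega)$ to the first of these spaces, and $\sP$ takes the second to $L^p(\Omega)$ \cite{Tri83,Joh96}. So \eqref{eq:N} gives the result for $p\geq2$. The case $p<2$ follows because $N$ is self-adjoint.
\end{proof}

\appendix

\section{A Rescaled Schauder Estimate}

\begin{lem}\label{lem:schauder}
Let $0<\gamma<1$ and $C_0=1+\max_M\ell$. There is a constant $C$ with the following property. If $p\in M$, $0<a\leq1$, and
\[
\frac a{C_0}\leq\varrho^2\leq\frac{C_0\,a}{\ell(p)+a^{1/3}},
\]
then for every $\phi\in C^\infty(M)$ and $0\leq k\leq2$,
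\[
\varrho^k|\nabla_b^k\phi(p)|\leq C\left(\|\phi\|_{L^\infty}+\varrho^2\|\bar LL\phi\|_\gamma+a^2\|T^2\phi\|_\gamma\right).
\]
\end{lem}

\begin{proof}
The hypotheses imply that $\varrho$, $a/\varrho$, $\varrho^3/a$, and $\varrho^2\ell(p)/a$ are bounded. Write $L=E_1+iE_2$ with $E_1,E_2$ real, and let $E_3=T$. Use the coordinates $y\mapsto\exp(\sum y_jE_j)p$. In these coordinates
\[
E_j=\frac{\partial}{\partial y_j}+\tfrac12\sum_iy_i[E_i,E_j](p)+O(|y|^2),
\]
with all derivatives of the coefficients bounded uniformly in $p$. Rescale by $y=(\varrho y_1',\varrho y_2',ay_3')$.

For $j=1,2$, the coefficient of $\partial/\partial y_3'$ in $\varrho E_j$ is $(\varrho/a)e(y)$, where $e$ is the coefficient of $\partial/\partial y_3$ in $E_j$. We have $e(0)=0$. By \eqref{eq:brackets}, the derivatives of $e$ in $y_1$ and $y_2$ at the origin are $O(\ell(p))$. So the first derivatives of $(\varrho/a)e$ in $y'$ at the origin are $O(\varrho^2\ell(p)/a+\varrho)$, and all its higher derivatives are $O(\varrho^3/a)$. All other coefficients of $\varrho E_1$, $\varrho E_2$, and $aE_3$ are bounded together with their derivatives, since $\varrho$ and $a/\varrho$ are bounded.

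These three vector fields thus have uniformly smooth coefficients in $y'$, and at the origin they equal the coordinate fields. Hence
\[
\varrho^2\bar LL+a^2T^2=(\varrho E_1)^2+(\varrho E_2)^2+(aE_3)^2+i[\varrho E_1,\varrho E_2]
\]
is uniformly elliptic on a ball of fixed radius, with a real principal part and uniformly smooth coefficients. The map from this ball to $M$ is uniformly Lipschitz, so it increases $C^\gamma$ norms by at most a fixed factor. The lemma now follows from the interior Schauder estimate \cite{GiTr01}, in which the complex first-order term is absorbed by the usual interpolation.
\end{proof}

\end{document}
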